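\documentclass[a4paper]{amsart}
\usepackage{a4wide,amssymb,amsmath}
\newcommand{\RR}{\mathbb R}
\newcommand{\la}{\Lambda}
\newcommand{\pa}{\partial}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\dip}{\mathsf d}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\jp}[1]{\langle #1\rangle}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Non-uniqueness in porous media]{Non-uniqueness for incompressible flow in porous media with fractional diffusion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a temperature carried by a Darcy flow in $\RR^N$, $N=2,3$, with diffusion of order $0<\alpha\le2$ and no source. Except when $N=\alpha=2$, we give an explicit datum of finite energy with a continuum of global solutions. All of them are smooth for positive times and satisfy the energy equality. The datum is singular at one point and has the scale-invariant regularity: it lies in $C^{1-\alpha}$ for $\alpha<1$, in $L^\infty$ for $\alpha=1$, and in weak $L^{N/(\alpha-1)}$ for $\alpha>1$. For $\alpha>1$ we also prove uniqueness for data in $L^{N/(\alpha-1)}$, and we show that the known condition of Prodi--Serrin type cannot be relaxed to its weak form.
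\end{abstract}

\maketitle

\section{Introduction}

According to Darcy's law, the velocity of a fluid in a porous medium is proportional to the sum of the pressure force and the buoyancy \cite{bear}. After normalizing the physical constants, the temperature $T$, the velocity $v$ and the pressure $p$ satisfy
\begin{equation}\label{dpm}
\pa_tT+v\cdot\nabla T=-\nu\la^\alpha T,\qquad v=-(\nabla p+Te_N),\qquad \dv v=0,
\end{equation}
where $\nu>0$, $\la=(-\Delta)^{1/2}$ and $0<\alpha\le2$. The system is called sub-critical, critical or super-critical according to whether $\alpha>1$, $\alpha=1$ or $\alpha<1$. It is invariant under $T\mapsto\lambda^{\alpha-1}T(\lambda x,\lambda^\alpha t)$. This scaling preserves the norms of $\dot H^{\sigma_c}$ and, when $\alpha>1$, of $L^{q_c}$, where
$$
\sigma_c=\frac N2+1-\alpha,\qquad q_c=\frac N{\alpha-1}.
$$

In \cite{ccgo}, Castro, C\'ordoba, Gancedo and Orive construct global weak solutions of \eqref{dpm} for all data in $L^2$. They obtain global strong solutions for $\alpha>1$, and regularity for $\alpha=1$ by the methods of \cite{cv,knv}. They prove uniqueness for $\alpha>1$ under a condition of Prodi--Serrin type, and they leave open whether weak solutions are unique in general. For this reason they work with two attractors, a strong one in $H^\sigma$, $\sigma>\sigma_c$, and a weak one in a space of trajectories. Well-posedness for $\alpha=1$ in critical Besov spaces is proved in \cite{yy}. For the classical case $\alpha=2$, $N=3$, the absence of a uniqueness theorem in $L^2$ is still an obstacle in the study of the long time behavior \cite{sww}.

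Without diffusion, weak solutions are not unique \cite{cfg}. Smooth solutions can also blow up, with a smooth source \cite{cmz,abc-ipm} and without one \cite{zheng,dai}. With diffusion, Vishik's method \cite{vishik} gives non-uniqueness in the energy class under a singular force, for the Navier--Stokes equations \cite{abc} and for the quasi-geostrophic equation \cite{cfms,ms}. For the unforced Navier--Stokes equations, Hou, Wang and Yang \cite{hwy} carried out the program of \cite{js} with computer assistance.

A second approach uses data made of infinitely many separated scales. Palasek \cite{pal} introduced it for a dyadic model, in which each scale amplifies the next smaller one and receives a quadratic feedback from it. Coiculescu and Palasek \cite{cp} used it for the Navier--Stokes equations with infinite energy. More recently, cascades that carry a perturbation from arbitrarily small scales to a fixed one have been developed for the planar Euler equations \cite{hqsz-e,choi,coi}, and by Hou, Qin, Song and Zhang \cite{hqsz} for Leray--Hopf solutions of the Navier--Stokes equations. These works are the closest to the present one, and the general plan of our proof is the one found in them. We do not know of a published example of non-uniqueness in the energy class for \eqref{dpm}.

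Here we settle the uniqueness question for \eqref{dpm} in dimensions two and three, for every order of diffusion. Our datum is a sum of rescaled copies of a slowly modulated horizontal wave $R\sin x_N$, with $R$ large. The proof rests on two features of Darcy's law.

First, such a wave amplifies a vertical dipole by the factor $e^{R(1+o(1))}$ before both are removed by diffusion. Unstable stratification is also the source of growth in \cite{cmz}. In our setting the growth can be bounded from below by a positivity argument on a lattice of frequencies, so no spectral analysis is needed.

Second, every perturbation $w$ releases potential energy, since $\int w\,v_N[w]\,dx=-\|v[w]\|_{L^2}^2$. Seen from the next larger scale, it therefore leaves behind a new vertical dipole, with a definite sign. In suitable units, the strength of the dipole passes from one scale to the next by a map close to $a\mapsto a^2$. The repelling fixed point $a=1$ produces the continuum of solutions.

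In section 2 we state the non-uniqueness theorem and prove the matching uniqueness result. In section 3 we define the datum and study the strong solutions generated by its partial sums. Section 4 treats the growth of a dipole in a model problem, and section 5 contains the estimates for the true linearized equation. In section 6 we pass from one scale to the next and complete the proof.

Our data are singular. We do not decide whether smooth solutions of the super-critical system can blow up.

\section{Weak solutions}

Non-uniqueness holds in the following class, which is much smaller than that of all weak solutions.

\begin{definition}
A regular solution with datum $T_0\in L^2(\RR^N)$ is a function $T\in C([0,\infty);L^2)$ such that $T(0)=T_0$, $T\in C^1((0,\infty);H^m)$ for every $m$, and \eqref{dpm} holds for $t>0$.
\end{definition}

A regular solution is a weak solution in the sense of \cite[Definition 3.1]{ccgo}. It satisfies
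$$
\|T(t)\|_{L^2}^2+2\nu\int_0^t\|\la^{\alpha/2}T\|_{L^2}^2\,d\tau=\|T_0\|_{L^2}^2\qquad\text{for all }t\ge0,
$$
so it is also a solution of Leray--Hopf type.

\begin{theorem}\label{main}
Let $N\in\{2,3\}$, $0<\alpha\le2$, $\nu>0$ and $(N,\alpha)\ne(2,2)$. There is a datum $T_0\in L^2(\RR^N)$ with a continuum of distinct regular solutions. The datum is smooth outside the origin, decreases rapidly at infinity, and satisfies
\begin{equation}\label{datumbound}
|\nabla^jT_0(x)|\le C_j|x|^{1-\alpha-j},\qquad j\ge0.
\end{equation}
Each of these solutions belongs to $C([0,\infty);H^\sigma)$ for $0\le\sigma<\sigma_c$. For $0<t\le1$ it satisfies $\|\nabla T(t)\|_{L^\infty}\le C/t$, and
\begin{itemize}
\item[i)] $\|T(t)\|_{C^{1-\alpha}}\le C$, if $\alpha<1$;
\item[ii)] $\|T(t)\|_{L^\infty}\le C$, if $\alpha=1$;
\item[iii)] $\|T(t)\|_{L^q}\le C_q\,t^{-1/p}$ for $q>q_c$ and $p=\alpha/(\alpha-1-N/q)$, if $\alpha>1$.
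\end{itemize}
\end{theorem}

\begin{remark}
Theorem 3.6 of \cite{ccgo} gives uniqueness in $L^p(0,\tau;L^q)$ for exactly the exponents in iii). Thus it becomes false if $L^p$ in time is replaced by weak $L^p$. Our proof also shows that each of the solutions is, on a fixed time interval, a limit of smooth solutions whose data tend to $T_0$ in $H^\sigma$ for all $\sigma<\sigma_c$. Hence the smooth flow on $\RR^N$ has no continuous extension to any of these spaces. Finally, by rescaling, $T_0$ can be made arbitrarily small in each of them.
\end{remark}

For $\alpha>1$, estimate \eqref{datumbound} places $T_0$ in weak $L^{q_c}$. The next result shows that this is optimal. It also covers the excluded case $N=\alpha=2$, where $q_c=2$. The proof combines the $\dot H^{-1/2}$ estimate used in \cite{ccgo} with a truncation.

\begin{theorem}\label{unique}
Let $N\in\{2,3\}$, $1<\alpha\le2$ and $T_0\in L^2\cap L^{q_c}$. Then there is at most one regular solution with datum $T_0$.
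\end{theorem}

\begin{proof}
Let $\Phi\ge0$ be convex and $C^1$, with $\Phi(0)=0$ and $\Phi'$ Lipschitz. Along a regular solution, $\int\Phi(T)\,dx$ is non-increasing for $t>0$ by the pointwise inequality of \cite{cc}, and it is continuous at $t=0$. By monotone convergence,
$$
\|(|T(t)|-h)_+\|_{L^{q_c}}\le\|(|T_0|-h)_+\|_{L^{q_c}},\qquad h>0.
$$
Given $\varepsilon>0$, we can therefore write $T(t)$ as the sum of a function of size at most $\varepsilon$ in $L^{q_c}$ and a function bounded in $L^{2q_c}$, uniformly in $t$. By the Calder\'on--Zygmund inequalities, the velocity $v[T]$ has a similar splitting.

Let $w=T_1-T_2$ be the difference of two regular solutions. The fluxes $T_iv[T_i]$ are bounded in $L^1$, so $|\hat w(\xi,t)|\le Ct|\xi|$. Together with the continuity in $L^2$, this gives $\|\la^{-1/2}w(t)\|_{L^2}\to0$ as $t\to0$. The H\"older, Calder\'on--Zygmund and Sobolev inequalities yield
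\begin{align*}
\frac12\frac d{dt}\|\la^{-\frac12}w\|_{L^2}^2+\nu\|\la^{\frac{\alpha-1}2}w\|_{L^2}^2
&=\int(T_1v[w]+w\,v[T_2])\cdot\nabla\la^{-1}w\,dx\\
&\le C\varepsilon\|\la^{\frac{\alpha-1}2}w\|_{L^2}^2+C_\varepsilon\|\la^{\frac{\alpha-1}4}w\|_{L^2}^2.
\end{align*}
We take $\varepsilon$ small and interpolate the last norm between the two on the left. Gronwall's inequality then gives $w=0$.
\end{proof}

\section{Strong solutions}

From now on $N$ and $\alpha$ are as in theorem \ref{main}, so that $\sigma_c>0$. We take $\nu=1$; the general case follows by considering $\nu T(x,\nu t)$. We write $x=(x',z)$ and $\xi=(k,\zeta)$, where $z$ and $\zeta$ are the vertical components. Darcy's law reads
$$
\widehat{v[w]}=\Big(\frac{k\zeta}{|\xi|^2},-M(\xi)\Big)\hat w,\qquad M(\xi)=\frac{|k|^2}{|\xi|^2}.
$$
We denote a Fourier multiplier and its symbol by the same letter. The symbol of $v$ has length $M^{1/2}\le1$.

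We call a function \emph{symmetric} if it is even in $x'$ and odd in $z$. Smooth solutions preserve this property. For symmetric $w$, the horizontal part of $v[w]$ is odd in $x'$ and the vertical part is odd in $z$. Hence
\begin{equation}\label{flux}
v[w](0)=0,\qquad \int w\,v[w]\,dx=-\|v[w]\|_{L^2}^2\,e_N.
\end{equation}
We use the standard local theory for data in $H^\infty$. In particular, a solution continues as long as $\|\nabla T\|_{L^\infty}+\|\nabla v\|_{L^\infty}$ is integrable in time.

All the parameters depend on one large number $R$:
\begin{gather*}
\lambda=e^{R/300},\qquad Z=e^R,\qquad L=e^{R^2},\qquad t_*=R^7,\qquad t_0=\lambda^{-\alpha}t_*,\qquad K(t)=R(1-e^{-t}),\\
s=100,\qquad \kappa=N+2-\alpha,\qquad \eta=\tfrac12\min\{\alpha,\sigma_c,\tfrac14\}.
\end{gather*}
Until the end of subsection 6.1, constants $C$ do not depend on $R$ or on the index $n$ below. The letter $Q$ stands for any quantity of the form $\exp(CR^{3/4})$. For large $R$, a factor $Q$ is absorbed by any positive power of $\lambda$, and a factor $e^{CR}$ by any positive power of $L$.

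Let $\cD w(x)=\lambda^{\alpha-1}w(\lambda x)$, and $\cD\theta(x,t)=\lambda^{\alpha-1}\theta(\lambda x,\lambda^\alpha t)$ for functions of time. Then $\cD$ maps solutions to solutions, and
\begin{equation}\label{scale}
\|\cD w\|_{H^\sigma}\le\lambda^{\sigma-\sigma_c}\|w\|_{H^\sigma},\qquad \sigma\ge0.
\end{equation}
Fix a radial Schwartz function $\chi$ with $\chi(0)=1$, whose Fourier transform is non-negative and supported in the unit ball. In particular $|\chi|\le1$. We define
\begin{equation}\label{datum}
\chi_*(x)=\chi\Big(\frac{x'}L,\frac zZ\Big),\qquad S_0=R\,\chi_*\sin z,\qquad T_0=\sum_{n\ge0}\cD^nS_0.
\end{equation}
Since $S_0$ is a Schwartz function with $S_0(0)=0$, the datum $T_0$ satisfies \eqref{datumbound} and decreases rapidly at infinity. By \eqref{scale}, the series converges in $H^\sigma$ for $0\le\sigma<\sigma_c$.

Let $S(t)=e^{-t\la^\alpha}S_0$. Its Fourier transform is supported where $|k|\le1/L$ and $||\zeta|-1|\le1/Z$. Let $\Theta_n$ be the solution with datum $\sum_{j=0}^n\cD^{-j}S_0$. This is the $n$th partial sum of $T_0$, written in the units of its smallest scale. We put $\Theta_{-1}=0$ and define $r_n$ by
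\begin{equation}\label{theta}
\Theta_n=\cD^{-1}\Theta_{n-1}+S+r_n,\qquad\text{so that}\qquad\Theta_n=\sum_{j=0}^n\cD^{-j}(S+r_{n-j}).
\end{equation}

\begin{lemma}\label{back}
For $R$ large and every $n\ge0$, the solution $\Theta_n$ exists on $[0,t_*]$. On this interval, the function $(X,z)\mapsto r_n(LX,z,t)$ has $H^{120}$ norm at most $L^{-7/4}$.
\end{lemma}

\begin{proof}
Throughout this proof we use the variables $y=(X,z)$, $X=x'/L$, and their dual variables $(k,\zeta)$. The equation keeps its form, with a non-negative multiplier as diffusion and with the divergence-free velocity
$$
\widehat{U[\theta]}=\frac{(k\zeta,-|k|^2)}{|k|^2+L^2\zeta^2}\,\hat\theta.
$$
The horizontal part of this symbol is at most $1/L$. The vertical part is at most $1$, and the integral of its square in $\zeta$ is at most $C|k|/L$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{Usmall}
\|\nabla U[\theta]\|_{L^\infty}\le CL^{-1/2}\|\theta\|_{H^4}.
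\end{equation}
On the support of $\hat S$ the whole symbol is $O(L^{-2})$. Therefore
$$
\|\nabla S\|_{L^\infty}\le CRe^{-t/2},\quad \|\nabla U[S]\|_{L^\infty}\le CRL^{-2},\quad \|U[S]\|_{L^2}\le CZ^2L^{-2},\quad \|\jp yS\|_{H^m}\le C_mZ^2.
$$

Suppose that the lemma holds for the indices less than $n$, and put $B=\cD^{-1}\Theta_{n-1}$. The operator $\cD^{-j}$ commutes with $U$ and multiplies the supremum of a gradient by $\lambda^{-j\alpha}$. So \eqref{theta} and \eqref{Usmall} give
$$
\|\nabla B\|_{L^\infty}\le CR\lambda^{-\alpha},\qquad \|\nabla U[B]\|_{L^\infty}\le CRL^{-2}.
$$
By symmetry $U[B](0)=0$, hence $|U[B](y)|\le CRL^{-2}|y|$. The remainder $r=r_n$ vanishes at $t=0$. Denoting the diffusion by $\tilde\la^\alpha$, it solves
$$
\pa_tr+\tilde\la^\alpha r+U[\Theta_n]\cdot\nabla r+U[r]\cdot\nabla(B+S)=-U[S]\cdot\nabla(B+S)-U[B]\cdot\nabla S.
$$
The right side is at most $CRZ^2L^{-2}$ in $L^2$, and $\int_0^{t_*}\|\nabla(B+S)\|_{L^\infty}dt\le CR$. Hence $\|r\|_{L^2}\le e^{CR}L^{-2}$.

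As long as $\|r\|_{H^{120}}\le L^{-7/4}$, the time integral of $\|\nabla\Theta_n\|_{L^\infty}+\|\nabla U[\Theta_n]\|_{L^\infty}$ is at most $CR$. Let $m=16\cdot120$. The datum of $\Theta_n$ has $\dot H^m$ norm at most $CZ^2$, so the usual energy estimate gives $\|\Theta_n\|_{\dot H^m}\le e^{CR}$. The same bound holds for the solution $B$ and for $S$, and thus $\|r\|_{H^m}\le e^{CR}$. Interpolating,
$$
\|r\|_{H^{120}}\le e^{CR}L^{-15/8}\le\tfrac12L^{-7/4}.
$$
A continuity argument completes the induction.
\end{proof}

We return to the variables $x$ and record what we need. Since $N\le3$, lemma \ref{back} gives
\begin{equation}\label{dead}
\|r_n(t)\|_{H^{120}}\le L^{-3/4},\qquad \|S(t_*)\|_{H^{120}}\le L^{-1}.
\end{equation}
Let $\|g\|_\cA=\int\jp\xi^{110}\,d|\hat g|(\xi)$. Multiplication by $g$ has norm at most $C\|g\|_\cA$ on $H^\sigma$ for $|\sigma|\le110$. Stretching the variables does not increase $\|g\|_\cA$, so lemma \ref{back} also gives $\|\nabla r_n\|_\cA\le CL^{-7/4}$. We set
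$$
u=v[\Theta_n],\qquad f=\pa_zS,\qquad b=\sum_{j=1}^n\pa_z\cD^{-j}S=\sum_{j=1}^n\lambda^{-j\alpha}f(\lambda^{-j}x,\lambda^{-j\alpha}t).
$$
The Fourier transforms of $f$ and $b$ are supported in $|k|\le1/L$. By \eqref{theta} and the support of $\hat S$, on $[0,t_*]$ we have
\begin{gather}
u(0,t)=0,\qquad \|\nabla u\|_\cA+\|\nabla_{x'}\Theta_n\|_\cA+\|\pa_z\Theta_n-f-b\|_\cA\le L^{-1/2},\label{B1}\\
\|f\|_\cA\le CRe^{-t/2},\qquad \|b\|_\cA\le CR\lambda^{-\alpha},\qquad \|f-Re^{-t}\chi_*\cos z\|_\cA\le CR/Z.\label{B2}
\end{gather}

\section{Growth of a dipole}

Let $\dip=\pa_z\delta_0$ be the vertical dipole. It satisfies $\cD\dip=\lambda^{-\kappa}\dip$. We follow its evolution under the linearization of \eqref{dpm} about the exact solution $Re^{-t}\sin z$:
\begin{equation}\label{model}
\pa_tV+\la^\alpha V=Re^{-t}\cos z\;MV,\qquad V(0)=\dip.
\end{equation}

\begin{lemma}\label{dipole}
The functions $V$, $v[V]$, $xV$ and $x\otimes v[V]$ are bounded by $R^Ce^{K(t)}$ in $H^{-4}$ for $0\le t\le t_*$, and in $H^1$ for $\frac12\le t\le t_*$. Moreover,
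\begin{equation}\label{E}
E:=\int_1^{t_*}\|v[V]\|_{L^2}^2\,dt\qquad\text{satisfies}\qquad Q^{-1}e^{2R}\le E\le Qe^{2R}.
\end{equation}
\end{lemma}

\begin{proof}
We have $\hat V=iY$, where $Y$ is real, odd in $\zeta$, and solves
\begin{equation}\label{lattice}
\pa_tY=-|\xi|^\alpha Y+\frac R2e^{-t}\big[(MY)(\xi+e_N)+(MY)(\xi-e_N)\big],\qquad Y(\xi,0)=\zeta.
\end{equation}
The solution is given by the convergent series obtained by iterating Duhamel's formula.

Let $m(t)=\min\{24t,12\}$ and $J=\jp{\xi/R}^{m(t)-j}$, with $j=1$ or $2$. Then
$$
J(\xi)\le(1+C/R)J(\xi\pm e_N),\qquad \pa_t\log J\le|\xi|^\alpha+C\,1_{\{t\le1/2\}}.
$$
Since $0\le M\le1$, a solution $y$ of the equation in \eqref{lattice} with an added source $g$ satisfies
\begin{equation}\label{sup}
\|Jy(t)\|_{L^\infty}\le Ce^{K(t)}\Big(\|Jy(0)\|_{L^\infty}+\int_0^te^{-K(\tau)}\|Jg(\tau)\|_{L^\infty}d\tau\Big).
\end{equation}
With $j=1$ this gives $|Y|\le R^Ce^{K(t)}\jp\xi^{1-m(t)}$. For $|\xi|\le\frac12$ we have $M(\xi\pm e_N)\le4|\xi|^2$, and \eqref{lattice} improves the bound to $|Y|\le R^Ce^{K(t)}|\xi|$.

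The gradient $\nabla Y$ solves the same equation with a source bounded by
$$
C|\xi|^{\alpha-1}|Y(\xi)|+CR\sum_\pm\frac{|Y(\xi\pm e_N)|}{|\xi\pm e_N|}\le R^Ce^{K(t)}\jp\xi^{2-m(t)}.
$$
Applying \eqref{sup} with $j=2$, we arrive at
\begin{equation}\label{Ybound}
|\xi|^{-1}|Y|+|\nabla Y|\le R^Ce^{K(t)}\jp\xi^{2-m(t)}.
\end{equation}
The symbol of $v$ is bounded and its gradient is $O(|\xi|^{-1})$. So \eqref{Ybound} proves all the upper bounds.

For the lower bound, fix $k$ with $|k|=R^{1/4}$ and put $y_j(t)=Y(k,j,t)$ for integers $j\ge0$. By oddness $y_0=0$. The $y_j$, $j\ge1$, then solve a closed system with positive data and non-negative off-diagonal coefficients. Hence $y_j\ge0$. Let
$$
l=\lfloor R^{1/8}\rfloor,\qquad c_j=\sin\frac{\pi j}{l+1},\qquad \Sigma=\sum_{j=1}^lc_jy_j.
$$
For $1\le j\le l$ we have $M(k,j)\ge1-R^{-1/4}$ and $|(k,j)|^\alpha\le2R^{1/2}$. Also $c_{j-1}+c_{j+1}=2c_j\cos\frac\pi{l+1}$. Dropping the non-negative term containing $y_{l+1}$, we obtain
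$$
\Sigma'\ge\big(Re^{-t}(1-CR^{-1/4})-2R^{1/2}\big)\Sigma,\qquad \Sigma(0)\ge1.
$$
Thus, at each time $t\in[\log R,1+\log R]$, some $y_j$ with $j\le l$ is at least $e^R/Q$. By \eqref{Ybound}, a bound of the same form holds for $Y$ on a ball of radius $1/Q$ around $(k,j)$, and on that ball $M\ge\frac12$. Since $\|v[V]\|_{L^2}^2=(2\pi)^{-N}\int MY^2d\xi$, the lower bound in \eqref{E} follows.
\end{proof}

\section{Growth and decay estimates}

Fix $n\ge0$. The linearization of \eqref{dpm} about $\Theta_n$ is $\pa_tw+\cL w=0$, where
$$
\cL w=\la^\alpha w+u\cdot\nabla w+v[w]\cdot\nabla\Theta_n=\la^\alpha w+u\cdot\nabla w-(f+b)Mw+\cE w.
$$
By \eqref{B1}, the operator $\cE$ defined by this identity has norm at most $CL^{-1/2}$ on $H^\sigma$ for $|\sigma|\le110$. Let $G(t,\tau)$, $0\le\tau\le t\le t_*$, be the propagator. We first show that it grows no faster than the solution of the model problem.

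\begin{lemma}\label{growth}
For $|\sigma|\le s+1$, the norm of $G(t,\tau)$ on $H^\sigma$ is at most $R^Ce^{K(t)-K(\tau)}$. If $t-\tau\ge\frac12$, the same bound holds for its norm from $H^{-s}$ to $L^2$.
\end{lemma}

\begin{proof}
Let $J$ be the multiplier $\jp{\xi/R}^\sigma$. The norms $\|Jw\|_{L^2}$ and $\|w\|_{H^\sigma}$ differ by a factor at most $R^C$. The mean value theorem gives
$$
\Big|\frac{J(\xi)}{J(\xi')}-1\Big|\le\frac{C|\xi-\xi'|\jp{\xi-\xi'}^{|\sigma|+1}}{R+|\xi'|}.
$$
By Young's inequality,
$$
\|[J,g]w\|_{L^2}\le CR^{-1}\|g\|_\cA\|Jw\|_{L^2},\qquad \|[J,u\cdot\nabla]w\|_{L^2}\le C\|\nabla u\|_\cA\|Jw\|_{L^2}.
$$
Moreover $\dv u=0$, $0\le M\le1$, and $|f+b|\le Re^{-t}+CR\lambda^{-\alpha}$ by \eqref{B2}. Therefore
\begin{equation}\label{energy}
\frac12\frac d{dt}\|Jw\|_{L^2}^2+\|\la^{\alpha/2}Jw\|_{L^2}^2\le\big(Re^{-t}+Ce^{-t/2}+CR\lambda^{-\alpha}\big)\|Jw\|_{L^2}^2.
\end{equation}
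The last two coefficients have bounded integrals over $[0,t_*]$. This proves the first claim.

For the second, let $\sigma$ increase linearly from $-s$ to $0$ during $[\tau,\tau+\frac12]$. The additional term is absorbed by the diffusion, because $2s\log\jp{\xi/R}\le|\xi|^\alpha+C$.
\end{proof}

Next we consider the adjoint equation, which is solved backward in time:
\begin{equation}\label{adj}
-\pa_\tau\Psi+\la^\alpha\Psi-u\cdot\nabla\Psi-M\big((f+b)\Psi\big)+\cE^*\Psi=g,\qquad \Psi(t)=\psi.
\end{equation}
The analogue of \eqref{energy} holds for it, with the same proof. The following lemma says that small horizontal frequencies are not amplified, while the others eventually decay.

Fix a smooth function $\beta:[0,\infty)\to[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

\begin{lemma}\label{split}
Let $\lambda^{-1}\le\varrho\le R^{-2}$, and let $P$ be the multiplier $\beta(|k|/\varrho)$. Let $\Psi$ solve \eqref{adj} on $[0,t]$, with $t\le t_*$, and put
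$$
\varepsilon=L^{-1/3}\Big(\|\psi\|_{H^{s+1}}+\int_0^t\|g\|_{H^{s+1}}\Big).
$$
Then, for $0\le\tau\le t$,
\begin{equation}\label{low}
\|P\Psi(\tau)\|_{H^s}\le R^C\Big(\|P\psi\|_{H^s}+\int_\tau^t\|Pg\|_{H^s}\Big)+\varepsilon.
\end{equation}
If $g=0$, then also
\begin{equation}\label{high}
\|(1-P)\Psi(\tau)\|_{H^s}\le R^Ce^{K(t)-K(\tau)-\varrho^\alpha(t-\tau)}\|(1-P)\psi\|_{H^s}+\varepsilon.
\end{equation}
The same estimates hold if $f$ and $\cE^*$ are replaced by zero in \eqref{adj}.
\end{lemma}

\begin{proof}
The energy estimate bounds $\|\Psi\|_{H^{s+1}}$ by $e^{CR}L^{1/3}\varepsilon$. By the supports of $\hat f$ and $\hat b$, the commutators of $P$ with $f$ and $b$ have norm at most $CR/(\varrho L)$ on $H^s$. By \eqref{B1}, its commutator with $u\cdot\nabla$ has norm at most $C\varrho^{-1}L^{-1/2}$ from $H^{s+1}$ to $H^s$.

Thus $P\Psi$ and $(1-P)\Psi$ solve \eqref{adj} without the term $\cE^*$, with sources $Pg$ and $(1-P)g$, up to errors of size $e^{CR}L^{-1/6}\varepsilon$ in $H^s$. Even after amplification by $e^{CR}$, these errors contribute at most $\varepsilon$. Estimate \eqref{high} now follows from the analogue of \eqref{energy}, since $|\xi|\ge\varrho$ on the Fourier support of $(1-P)\Psi$.

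For \eqref{low}, we use the multiplier $J=\jp\xi^s\omega(\zeta)$. Here $1/R\le\omega\le1$ and $|\omega'|\le C$, with $\omega=1/R$ for $|\zeta|\le\frac14$ and $\omega=1$ for $|\zeta|\ge\frac13$. The commutator $[J,u\cdot\nabla]$ has norm at most $CL^{-1/2}$ from $H^{s+1}$ to $L^2$, so it is one more error of the type above. The operator $JMbJ^{-1}$ has norm at most $CR^2\lambda^{-\alpha}$.

On functions with frequencies $|k'|\le2\varrho$, the Fourier kernel of $JMfJ^{-1}$ is bounded by
$$
C\,M(\xi)\,\frac{\omega(\zeta)}{\omega(\zeta')}\,|\hat f(\xi-\xi')|.
$$
If $|\zeta|\le\frac14$, the support of $\hat f$ forces $|\zeta'|\ge\frac13$, and the quotient equals $1/R$. If $|\zeta|\ge\frac14$, then $M(\xi)\le C\varrho^2\le CR^{-4}$, and the quotient is at most $R$. So this operator has norm at most $CR^{-1}\|f\|_\cA\le Ce^{-\tau/2}$. Both norms have bounded time integrals, and the energy estimate for $JP\Psi$ gives \eqref{low}.
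\end{proof}

Take $\varrho=R^{-2}$ and $t\in[t_*-1,t_*]$. The exponent in \eqref{high} is then at most $Re^{-\tau}-R^{-4}(t-\tau)\le1$, as one sees by separating $\tau\le t_*/2$ from $\tau\ge t_*/2$. Hence no exponential gain is left at the end of the interval:
\begin{equation}\label{final}
\|G(t,\tau)^*\psi\|_{H^s}\le R^C\|\psi\|_{H^{s+1}},\qquad t_*-1\le t\le t_*,\quad 0\le\tau\le t.
\end{equation}
Test functions that live on the next larger scale are almost unchanged by the adjoint flow.

\begin{lemma}\label{test}
Suppose that $\|\varphi\|_{H^s}\le1$ and that $\hat\varphi$ is supported in $|\xi|\le\lambda^{1/24}$. Let $\psi=\varphi(\cdot/\lambda)$ and $\Psi(\tau)=G(t_*,\tau)^*\psi$. Then, for $0\le\tau\le t_*$,
$$
\|\Psi(\tau)\|_{H^s}\le C\lambda^{N/2},\qquad |\lambda\nabla\Psi(x,\tau)-\nabla\varphi(0)|\le C\min\{1,|x|/\lambda\}+R^C\lambda^{-2\eta}.
$$
\end{lemma}

\begin{proof}
Let $\Psi_0$ solve \eqref{adj} with $t=t_*$ and with $f$, $\cE^*$ and $g$ replaced by zero. Put $\varphi_0(x,\tau)=\Psi_0(\lambda x,\lambda^\alpha\tau)$. On $[0,t_0]$, this function solves an equation of the same form, with $\varphi_0(t_0)=\varphi$ and with coefficients
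$$
\tilde u=\cD u,\qquad \tilde b(x,\tau)=\lambda^\alpha b(\lambda x,\lambda^\alpha\tau).
$$
By \eqref{B1} and the formula for $b$, we have $\tilde u(0)=0$, $\|\nabla\tilde u\|_\cA\le1$ and $\|\tilde b\|_\cA\le CR$. As $Rt_0\le1$, the energy estimate gives $\|\varphi_0\|_{H^s}\le C$. Differentiating the equation at $x=0$ gives $|\pa_\tau\nabla\varphi_0(0,\tau)|\le CR$. Consequently
\begin{equation}\label{psi0}
\|\Psi_0\|_{H^s}\le C\lambda^{N/2},\qquad |\lambda\nabla\Psi_0(x,\tau)-\nabla\varphi(0)|\le C\min\{1,|x|/\lambda\}+CRt_0.
\end{equation}

The difference $\Psi_1=\Psi-\Psi_0$ solves \eqref{adj} with zero final value and $g=M(f\Psi_0)-\cE^*\Psi_0$. We use lemma \ref{split} with $\varrho=\lambda^{-23/24}$, so that $(1-P)\psi=0$. Applying \eqref{high} to $\Psi$ and to $\Psi_0$ gives $\|(1-P)\Psi_1\|_{H^s}\le L^{-1/4}$.

To estimate $Pg$, split $\Psi_0$ at the frequency $|\xi|=\frac12$. The high part has $H^s$ norm at most $C\lambda^{N/2-s}$. The product of $f$ with the low part has frequencies $|\zeta|\ge\frac13$, where the symbol of $PM$ is at most $C\varrho^2$. Hence $\|Pg\|_{H^s}\le CR\varrho^2\lambda^{N/2}$, while $\|g\|_{H^{s+1}}\le e^{CR}$. By \eqref{low},
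$$
\|P\Psi_1\|_{H^s}\le R^C\varrho^2\lambda^{N/2}.
$$
Since $P\Psi_1$ has frequencies $|k|\le2\varrho$, the Cauchy--Schwarz inequality gives
$$
\|\nabla P\Psi_1\|_{L^\infty}\le C\varrho^{(N-1)/2}\|P\Psi_1\|_{H^2}\le R^C\lambda^{-\frac32+\frac{N+3}{48}}\le R^C\lambda^{-11/8}.
$$
We add these bounds to \eqref{psi0} and recall that $2\eta\le\min\{\alpha,\frac14\}$.
\end{proof}

\section{Non-uniqueness}

\subsection{From one scale to the next}

We measure dipoles in units of
$$
a_*=\lambda^\kappa/E.
$$
By \eqref{E} and $e^R=\lambda^{300}$,
\begin{equation}\label{astar}
Q^{-1}\lambda^{\kappa-600}\le a_*\le Q\lambda^{\kappa-600},\qquad e^{2R}a_*^2\le Q\lambda^\kappa a_*.
\end{equation}
We say that a symmetric function $w\in H^\infty$ is \emph{close to} $a\dip$ if
\begin{equation}\label{close}
\|w\|_{H^s}\le\lambda^{s+3}a_*,\qquad \|w-a\dip\|_{H^{-s}}\le\lambda^{-\eta}a_*.
\end{equation}

\begin{proposition}\label{step}
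Let $R$ be large, $n\ge0$ and $0\le a\le2a_*$, and let $w_0$ be close to $a\dip$. Then the solution $\theta$ of \eqref{dpm} with $\theta(t_0)=\Theta_n(t_0)+w_0$ exists on $[t_0,t_*]$, and $w=\theta-\Theta_n$ satisfies $\|w\|_{H^s}\le1$ there. Define
$$
a'=\lambda^{-\kappa}\int_{t_0}^{t_*}\|v[w]\|_{L^2}^2\,dt,\qquad w'=\cD\big(\theta(t_*)\big)-\Theta_{n-1}(t_0).
$$
Then $w'$ is close to $a'\dip$, and
\begin{equation}\label{square}
\Big|\frac{a'}{a_*}-\Big(\frac a{a_*}\Big)^2\Big|\le\lambda^{-\eta/2}.
\end{equation}
Moreover, $a'$ and $w'$ depend continuously on $w_0$, with the $L^2$ topology for $w_0$ and $w'$.
\end{proposition}

\begin{proof}
The perturbation solves
$$
\pa_tw+\cL w=-\dv F,\qquad F=w\,v[w].
$$

\emph{Step 1: existence.} We use \eqref{energy} with $\sigma=s$. The nonlinear term adds at most $R^C\|Jw\|_{L^2}^3$ to the right side, by the usual commutator estimate. So, as long as $\|w\|_{H^s}\le\lambda^{-1}$, inequality \eqref{energy} holds with the further coefficient $R^C\lambda^{-1}$, whose time integral is small. This gives
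\begin{equation}\label{crude}
\|w(t)\|_{H^s}\le R^C\lambda^{103}e^{K(t)}a_*.
\end{equation}
By \eqref{astar} and $\kappa\le5$, the right side is less than $\lambda^{-2}$. Thus the solution exists up to $t_*$ and satisfies \eqref{crude}. The continuous dependence follows from the $L^2$ estimate for the difference of two solutions.

\emph{Step 2: the leading term.} Put $W=w$ for $t<1$ and $W=w-aV$ for $t\ge1$. We claim that
\begin{equation}\label{W}
\|W(t)\|_{L^2}\le R^C\lambda^{-\eta}e^Ra_*,\qquad t_0\le t\le t_*.
\end{equation}
For $t<1$ this follows from \eqref{crude}, since $e^{K(1)}=e^R\lambda^{-300/e}\le e^R\lambda^{-110}$.

For $t\ge1$ we apply Duhamel's formula from the time $t_0$ to the equation
$$
(\pa_t+\cL)(w-aV)=-\dv F-aH,\qquad H=u\cdot\nabla V-(f+b-Re^{-t}\cos z)MV+\cE V.
$$
Both $u$ and $1-\chi_*$ vanish at the origin. By Taylor's formula,
$$
u=\sum_ix_iu_i,\qquad 1-\chi_*=\sum_ix_i\chi_i,\qquad \|u_i\|_\cA\le CL^{-1/2},\qquad \|\chi_i\|_\cA\le C/Z.
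$$
Lemma \ref{dipole} and \eqref{B2} then bound $H(\tau)$ by $R^C\lambda^{-\alpha}e^{K(\tau)}$, in $H^{-s}$ for all $\tau$ and in $L^2$ for $\tau\ge\frac12$. They also give $\|V(t_0)-\dip\|_{H^{-s}}\le R^Ct_0$ through \eqref{model}, so that
$$
\|w_0-aV(t_0)\|_{H^{-s}}\le R^C\lambda^{-\eta}a_*.
$$
We use the second part of lemma \ref{growth} for this initial value and for $H(\tau)$ with $\tau\le\frac12$, and the first part for $\tau\ge\frac12$. These contributions are bounded as in \eqref{W}.

Finally, $\|\dv F\|_{L^2}\le C\|w\|_{H^s}^2$. By \eqref{crude}, lemma \ref{growth} and \eqref{astar}, the contribution of $F$ is at most
$$
R^C\lambda^{206}e^{2R}a_*^2\le Q\lambda^{211}a_*\le\lambda^{-1}e^Ra_*.
$$
This proves \eqref{W}.

It follows that $|\lambda^\kappa a'-a^2E|\le R^C\lambda^{-\eta}e^{2R}a_*^2$. With \eqref{astar}, this gives \eqref{square}, and in particular $a'\le5a_*$. We also obtain two bounds for the flux:
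\begin{equation}\label{F}
\int_{t_0}^{t_*}\!\!\int|F|\,dx\,dt\le Q\lambda^\kappa a_*,\qquad \int_{t_0}^{t_*}\!\!\int|F|\min\{1,|x|/\lambda\}\,dx\,dt\le Q\lambda^{\kappa-2\eta}a_*.
\end{equation}
For the second one, write $F=aVv[w]+aWv[V]+Wv[W]$ when $t\ge1$, and $F=Wv[W]$ when $t<1$. The terms containing $V$ gain a factor $\lambda^{-1}$ by the weighted bounds of lemma \ref{dipole}. The term $Wv[W]$ gains $\lambda^{-2\eta}$ by \eqref{W}.

\emph{Step 3: the size at the final time.} For $\Psi(\tau)=G(t,\tau)^*\psi$ we have
\begin{equation}\label{dual}
\jp{w(t),\psi}=\jp{w_0,\Psi(t_0)}+\int_{t_0}^t\!\!\int F\cdot\nabla\Psi\,dx\,d\tau.
\end{equation}
Since $\|w_0\|_{H^{-s}}\le Ca_*$, estimates \eqref{final} and \eqref{F} give
$$
\|w(t)\|_{H^{-s-1}}\le Q\lambda^\kappa a_*,\qquad t_*-1\le t\le t_*.
$$
On this interval, $y=\|Jw\|_{L^2}^2$ satisfies $y'+2\|\la^{\alpha/2}Jw\|_{L^2}^2\le Cy$, by step 1. Splitting the frequencies at $|\xi|^\alpha=R^2$, we find
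$$
R^2y\le\|\la^{\alpha/2}Jw\|_{L^2}^2+R^C\|w\|_{H^{-s-1}}^2.
$$
Hence $y'\le-R^2y+Q(\lambda^\kappa a_*)^2$. As $y(t_*-1)\le1$ and $e^{-R^2}\le a_*^2$, we conclude that $\|w(t_*)\|_{H^s}\le Q\lambda^\kappa a_*$.

Put $\bar w=\cD(w(t_*))$. By \eqref{scale} and $\kappa-\sigma_c=1+N/2\le\frac52$,
\begin{equation}\label{wbar}
\|\bar w\|_{H^s}\le\tfrac12\lambda^{s+3}a_*,\qquad \|\bar w\|_{L^2}\le\lambda^3a_*.
\end{equation}
By \eqref{theta}, $w'=\bar w+\cD\big(S(t_*)+r_n(t_*)\big)$. The last term is at most $L^{-1/2}$ in $H^s$, by \eqref{dead}. So $w'$ satisfies the first inequality in \eqref{close}.

\emph{Step 4: the new dipole.} Let $\|\varphi\|_{H^s}\le1$, and write $\varphi=\varphi_1+\varphi_2$, where $\varphi_1$ contains the frequencies $|\xi|\le\lambda^{1/24}$. Since $s/24>4$, estimate \eqref{wbar} gives
$$
|\jp{\bar w,\varphi_2}|+|\jp{a'\dip,\varphi_2}|\le C\lambda^{-1}a_*.
$$
Next, $\jp{\bar w,\varphi_1}=\lambda^{1-\kappa}\jp{w(t_*),\varphi_1(\cdot/\lambda)}$. We evaluate this by \eqref{dual} and lemma \ref{test}. The term containing $w_0$ contributes at most
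$$
C\lambda^{1-\kappa+N/2}a_*=C\lambda^{-\sigma_c}a_*\le C\lambda^{-2\eta}a_*.
$$
This is where $\sigma_c>0$ is essential. By \eqref{F}, the term containing $F$ contributes
$$
\lambda^{-\kappa}\,\nabla\varphi_1(0)\cdot\int_{t_0}^{t_*}\!\!\int F\,dx\,dt+O(Q\lambda^{-2\eta}a_*).
$$
By \eqref{flux}, the main term equals $-a'\pa_z\varphi_1(0)=\jp{a'\dip,\varphi_1}$. Altogether,
$$
\|w'-a'\dip\|_{H^{-s}}\le Q\lambda^{-2\eta}a_*\le\lambda^{-\eta}a_*.\qedhere
$$
\end{proof}

\subsection{Proof of theorem \ref{main}}

We now fix $R$ so large that all the previous results hold. From here on, constants may depend on $R$. Let $\dip_\lambda$ have Fourier transform $i\zeta\beta(|\xi|/\lambda)$. For $0\le a\le2a_*$, the function $a\dip_\lambda$ is close to $a\dip$. Fix also $\phi\in C_c^\infty$, independent of $R$, with $\jp{\dip,\phi}=1$.

\emph{Solutions starting at a small scale.} Let $m\ge0$ be an integer, and set $a_m=a$ and $w_m=a\dip_\lambda$. As long as $a_n\le2a_*$, proposition \ref{step} with index $n$ takes $(a_n,w_n)$ to a new pair $(a_{n-1},w_{n-1})$. Call $\theta_n$ the solution used in this step. By the definition of $w'$, the functions $\cD^n\theta_n$ fit together into one smooth solution of \eqref{dpm} on the consecutive intervals
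$$
I_n=[\lambda^{-(n+1)\alpha}t_*,\lambda^{-n\alpha}t_*].
$$

We claim that for each $n=m,m-1,\dots,-1$ there is a closed interval of values of $a$ on which $a_n$ is defined and continuous, takes values in $[0,2a_*]$, is at most $a_*/4$ at the left end, and equals $2a_*$ at the right end. This is clear for $n=m$. If it holds for $n$, then $a_{n-1}$ is continuous and non-negative on the same interval. By \eqref{square}, it is at most $a_*/4$ at the left end and at least $3a_*$ at the right end. We cut the interval at the first point where $a_{n-1}=2a_*$, and the claim follows.

On the last interval, the solution $T^m$ is defined up to the time $t_*$, and $\cD(T^m(t_*))=w_{-1}$. The quantity
$$
\ell(T^m)=a_*^{-1}\jp{\cD(T^m(t_*)),\phi}=a_{-1}/a_*+O(\lambda^{-\eta})
$$
is continuous in $a$. So, given any $\mu\in[\frac12,\frac32]$, we can choose $a$ such that $\ell(T^m)=\mu$.

\emph{Passage to the limit.} Fix $\mu$ and let $m\to\infty$. On each $I_n$, the solutions $T^m$ are bounded in $H^s$ and uniformly Lipschitz in time with values in $H^{s-2}$. A subsequence therefore converges on every $I_n$, weakly in $H^s$ at each time and locally uniformly in space and time. The limit $T$ solves \eqref{dpm} on $(0,t_*]$, and $\ell(T)=\mu$. By \eqref{theta},
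\begin{equation}\label{expansion}
T=\sum_{j=0}^n\cD^j(S+r_j)+\cD^nw^{(n)}\quad\text{on }I_n,\qquad \sup_{t_0\le t\le t_*}\|w^{(n)}(t)\|_{H^s}\le1.
\end{equation}
The energy estimate gains $\alpha/2$ derivatives at almost every later time. Repeating it, we see that $T$ is smooth, with values in every Sobolev space, for $t>0$.

The first inequality in \eqref{close}, applied to $w_{-1}$, and \eqref{astar} show that $\|T(t_*)\|_{H^s}\le\lambda^{-1}$. As in \cite[Theorem 2.5]{ccgo}, the inequality $\|\la^sT\|_{L^2}^2\le\|\la^{\alpha/2}T\|_{L^2}^2+\|\la^{s+\alpha/2}T\|_{L^2}^2$ gives
$$
\frac12\frac d{dt}\big(\|T\|_{L^2}^2+\|\la^sT\|_{L^2}^2\big)\le(C\|T\|_{H^s}-1)\|\la^sT\|_{L^2}^2,
$$
with $C$ independent of $R$. Hence $T$ continues for all time and stays bounded in $H^s$ for $t\ge t_*$.

\emph{The initial value.} The functions $S+r_j$ and $w^{(n)}$ in \eqref{expansion} are bounded in $H^s$, uniformly in $j$, $n$ and time. Let $0\le\sigma<\sigma_c$. By \eqref{scale}, the $j$th term of the sum is $O(\lambda^{j(\sigma-\sigma_c)})$ in $H^\sigma$, and the last term is $O(\lambda^{n(\sigma-\sigma_c)})$. For fixed $j$, the $j$th term tends to $\cD^jS_0$ as $t\to0$. By dominated convergence, $T(t)\to T_0$ in $H^\sigma$. The same argument shows that the starting values of $T^m$ tend to $T_0$ in $H^\sigma$.

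Thus $T$ is a regular solution with datum $T_0$. Different values of $\mu\in[\frac12,\frac32]$ give different solutions.

\emph{The remaining bounds.} On $I_n$, the time $t$ is comparable to $\lambda^{-n\alpha}$. From \eqref{expansion},
$$
\|\nabla T\|_{L^\infty}\le C\sum_{j\le n}\lambda^{j\alpha}\le\frac Ct.
$$
If $\alpha>1$ and $q>q_c$, then
$$
\|T\|_{L^q}\le C\sum_{j\le n}\lambda^{j(\alpha-1-N/q)}\le Ct^{-1/p}.
$$
If $\alpha<1$, then $T$ is bounded and
$$
|T(x+h)-T(x)|\le C\sum_{j\ge0}\lambda^{j(\alpha-1)}\min\{1,\lambda^j|h|\}\le C|h|^{1-\alpha}.
$$
If $\alpha=1$, the partial sums of \eqref{datum} are uniformly bounded, because $S_0$ is a Schwartz function vanishing at the origin. By the maximum principle \cite{cc}, so are the solutions $\cD^n\Theta_n$. Then $T$ is bounded by \eqref{expansion}. This completes the proof of theorem \ref{main}.\qed

\end{document}
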